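\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1\right\|}

\begin{document}
\title[Stable inelastic collapse]{Stable inelastic collapse for every restitution coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ identical hard balls in $\Rr^d$ colliding with a restitution coefficient $r<1$. Such a system may collapse, i.e.\ undergo infinitely many collisions in finite time. We prove that for every $r<1$ and every $d$, collapse occurs on an open set of initial data once $N$ is large. For $d\geq2$ it suffices that $N(1-r)\geq10^4$. On the line, all data with decreasing velocities collapse when $N$ exceeds a threshold of order $(1-r)^{-1}\log(1-r)^{-1}$. As an application, a gas of positive density collapses within any prescribed time, except with a probability exponentially small in the volume. We end with explicit examples.
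\end{abstract}

\maketitle

\section{Introduction}

A system of inelastic hard balls consists of $N$ identical balls in $\Rr^d$ which move freely until two of them touch. At that moment the normal component of their relative velocity is reversed and multiplied by the \textit{restitution coefficient} $r\in(0,1)$. This is the basic particle model of a granular gas. It is also a billiard in $\Rr^{dN}$ with a non-specular reflection law. For $r=1$, Alexander \cite{Al} proved that the dynamics is defined for all time for almost every initial datum. For $r<1$ the collision times may accumulate, a phenomenon called \textit{inelastic collapse} \cite{BM,MY92,MY94}. We call a collapse \textit{stable} if it occurs on an open set of data.

Stable collapse is known for a few strongly inelastic particles. Three rods on the line can collapse only for $r\leq7-4\sqrt3\approx0.072$ \cite{MY92,CGM}. Four rods have stable periodic collision patterns in certain windows of $r$ \cite{CDKK}; see also \cite{BC,DH,CD}. For $d\geq2$, Zhou and Kadanoff \cite{ZK} found that three balls collapse stably for $r<9-4\sqrt5\approx0.056$, and Dolmaire and Vel\'azquez \cite{DV1} gave a rigorous construction for small $r$. For $r$ near $1$, Benedetto and Caglioti \cite{BC} showed that $N$ rods cannot collapse if $N(1-r)\lesssim2\log2$, and they constructed special collapsing solutions if $N(1-r)\gtrsim2\pi$. These solutions are expected to be unstable. Finding stable collapses of five or more particles is listed as an open problem in \cite[Section~1]{DV1}. In particular, these results leave open whether Alexander's theorem holds for all $N$ when the inelasticity is weak.

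In this paper we show that it does not, in any dimension.

\begin{theorem}\label{th:intro1}
Let $d\geq2$. If $N(1-r)\geq10^4$, then there is a non-empty open set of initial data of $N$ balls, all of which collapse.
\end{theorem}

\begin{theorem}\label{th:intro2}
Let $d=1$ and $\eps=(1-r)/2$. If
\begin{equation}\label{eq:Nline}
N\geq2+\frac1\eps\left(1+\sqrt{2\log(1/\eps)}\right)^2,
\end{equation}
then every initial datum whose velocities decrease strictly from left to right collapses.
\end{theorem}

By the lower bound of \cite{BC}, the number of rods which take part in the collapse of Theorem~\ref{th:intro2} tends to infinity as $r\to1$. The order $\eps^{-1}\log(1/\eps)$ in \eqref{eq:Nline} is the one predicted by McNamara and Young \cite{MY92}. Theorem~\ref{th:trapped} shows that it is optimal among criteria valid for every order of the collisions. We do not determine the least $N$ for which a stable collapse exists, and the constant $10^4$ has not been optimized.

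Two difficulties have to be overcome. The first is that the order of the collisions is unknown. The constructions cited above prescribe a periodic order and study one product of matrices, but a perturbation of a large system need not respect that order. We treat instead all orders at once. This resembles the approach of Duarte, Gaiv\~ao and Soufi \cite{DGS} to non-specular billiards in polytopes. They replace orbits by \textit{trajectories}, which record only velocities and normals, and prove estimates uniformly over all trajectories. In a polyhedral cone, extending a theorem of Sinai \cite{Si}, they bound the escaping time by means of a linear functional whose increments control the length of the zigzag path of velocities. We use one coordinate for each wall; up to a factor, their sum is that functional. A collision lowers exactly one coordinate, and we find cones of positive vectors which no trajectory can leave (see Definition~\ref{def:trapping}). In these cones the escaping time is infinite, whatever the order of the collisions.

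The second difficulty appears for $d\geq2$, where the walls of the billiard are curved. Tangential velocities pull touching balls apart, so the time left before the collapse must decay faster than the normal velocities \cite{ZK,DV2}. We place the balls on a ring, which has both a narrow and a wide trapping cone. The narrow cone keeps the coordinates of the velocity comparable. The wide cone, applied to a combination of velocity and position, bounds the remaining time. Together they show that this time is divided by $144$ before the velocity coordinates are divided by more than $120$ (Proposition~\ref{prop:contraction}).

The two theorems have the following consequences.

\begin{corollary}\label{cor:alexander}
Let $d\geq1$ and $0<r\leq1$. Free flight and binary collisions define the dynamics globally, for every $N$ and almost every datum, if and only if $r=1$.
\end{corollary}

\begin{corollary}\label{cor:gas}
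Let $d\geq1$, $r<1$ and $T>0$. A gas of any fixed positive activity, started from a Gibbs state on a torus, collapses by time $T$ with a probability tending to one exponentially fast in the volume.
\end{corollary}

Section~\ref{sec:def} fixes the notation and states the results precisely. Section~\ref{sec:generic} shows that multiple collisions are negligible. The trapping cones are built in Section~\ref{sec:cones}, and Section~\ref{sec:contraction} deals with the curvature of the walls. The main statements are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:examples} contains examples.

\section{Definitions and Statements}\label{sec:def}

Throughout, $0<r<1$ and
$$\alpha=\frac{1+r}2,\qquad\eps=\frac{1-r}2,$$
so that $\alpha+\eps=1$, $\alpha-\eps=r$ and $2\alpha-r=1$. Inequalities between vectors are meant entry by entry, and $\norm{\cdot}$ is the maximum norm.

\subsection{Motions}
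The balls have unit mass and unit diameter. An \textit{initial datum} is a point $(q,v)\in\Rr^{dN}\times\Rr^{dN}$ with $|q_i-q_j|>1$ for $i\neq j$. Balls $i$ and $j$ can \textit{collide} if $n=q_j-q_i$ is a unit vector and $g=\langle v_i-v_j,n\rangle>0$. The collision replaces their velocities by
\begin{equation}\label{eq:law}
v_i'=v_i-\alpha g\,n,\qquad v_j'=v_j+\alpha g\,n .
\end{equation}
It lowers $\sum_i|v_i|^2$ by $2\alpha\eps g^2$.

\begin{defn}\label{def:motion}
A \textit{motion on $[0,T]$} is a continuous path $q(t)$ with $|q_i(t)-q_j(t)|\geq1$ for $i\neq j$, whose velocity changes only through finitely many collisions. Collisions at the same instant are performed one after another, in any order. A datum \textit{collapses by time $T$} if no motion on $[0,T]$ starts from it.
\end{defn}

For almost every datum this is the usual notion of collapse (see Section~\ref{sec:generic}). Unless stated otherwise, a quantity at time $t$ is evaluated after all collisions at that instant.

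\subsection{Lines and rings}
We consider two arrangements. A \textit{line} is a system with $d=1$ and $q_1<\dots<q_N$. Its \textit{bonds} are the indices $k=1,\dots,N-1$. A \textit{ring} is a system with $d\geq2$ and $N\geq3$ whose balls and bonds are indexed by $\Zz/N\Zz$, and in which only consecutive balls touch. In both cases bond $k$ joins balls $k$ and $k+1$. Its gap, direction and closing speed are
$$s_k=|q_{k+1}-q_k|-1,\qquad n_k=\frac{q_{k+1}-q_k}{|q_{k+1}-q_k|},\qquad g_k=\langle v_k-v_{k+1},n_k\rangle .$$
Between collisions $\dot s=-g$. Define the matrix $G=G(q)$ by
$$(GZ)_k=2Z_k-c_kZ_{k-1}-c_{k+1}Z_{k+1}.$$
On the line $c_k=1$, and we set $Z_0=Z_N=0$. On a ring $c_k=\langle n_{k-1},n_k\rangle$, and we always assume $0<c_k<1$.

In both cases $G=2(I-A)$, where $A$ is non-negative and irreducible with spectral radius less than one. Hence $G^{-1}$ has positive entries. We use the coordinates
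$$X=G^{-1}s\geq0,\qquad P=G^{-1}g .$$

\begin{remark}
$G$ is the Gram matrix of the wall normals $\nabla s_k\in\Rr^{dN}$, and the projection of $v$ on their span is $-\sum_kP_k\nabla s_k$. Up to a positive factor, $-\sum_kP_k$ is the component of $v$ along the barycentric direction used in \cite[Section~4]{DGS}. On the line, $P_k$ is the momentum of the first $k$ rods in the centre of mass frame.
\end{remark}

\subsection{Trajectories}
Let $R_k$ be the linear map which changes only the $k$-th entry of a vector, according to
\begin{equation}\label{eq:Rk}
(R_kZ)_k=Z_k-\alpha(GZ)_k=\alpha(c_kZ_{k-1}+c_{k+1}Z_{k+1})-rZ_k .
\end{equation}
This is a step of the classical over-relaxation method for $G$. We call the step $Z\mapsto R_kZ$ \textit{admissible} if $(GZ)_k\geq0$. An admissible step increases no entry.

\begin{lemma}\label{lem:collision}
A collision at bond $k$ leaves $G$ and $X$ unchanged. It acts by the admissible step $R_k$ on $P$, and on $\sigma P-X$ for every $\sigma\geq0$.
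\end{lemma}

\begin{proof}
The positions do not change. By \eqref{eq:law}, $g_k$ decreases by $2\alpha g_k$, while $g_{k-1}$ and $g_{k+1}$ increase by $\alpha c_kg_k$ and $\alpha c_{k+1}g_k$. Thus $g'=g-\alpha g_kGe_k$, where $e_k$ is the $k$-th basis vector, and $P'=P-\alpha g_ke_k=R_kP$. Since $(GX)_k=s_k=0$, we have $R_kX=X$ and $(G(\sigma P-X))_k=\sigma g_k\geq0$.
\end{proof}

\begin{defn}\label{def:trapping}
Fix $G$. A \textit{trajectory} is a sequence of admissible steps. A vector is \textit{trapped} if no finite trajectory takes it to a vector $Z$ with $GZ\leq0$. A \textit{trapping cone} is a convex cone of vectors with positive entries which is preserved by all admissible steps.
\end{defn}

The condition $GP\leq0$ says that no bond is closing. It implies $P\leq0$, so every vector in a trapping cone is trapped.

\subsection{Main results}
For a line or a ring whose initial closing speeds are all positive, put
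$$T_0=\max_k\frac{s_k(0)}{g_k(0)} .$$

\begin{theorem}\label{th:ring}
Let $d\geq2$ and $N(1-r)\geq10^4$. Let $\bar q_1,\dots,\bar q_N$ be the consecutive vertices of a planar regular polygon of side one, centred at the origin of $\Rr^d$. There is $\rho>0$ such that every datum with
$$\max_i|q_i-\bar q_i|<\rho,\qquad\sum_i|v_i|^2<1,\qquad\min_kg_k>0,\qquad T_0<\rho\min_kg_k$$
collapses by time $2T_0$.
\end{theorem}

These conditions are open. They hold for $q=(1+a)\bar q$ and $v=-b\bar q$, if first $b>0$ and then $a>0$ are chosen small. So Theorem~\ref{th:ring} implies Theorem~\ref{th:intro1}.

\begin{theorem}\label{th:line}
Let $d=1$ and assume \eqref{eq:Nline}. Every datum with $q_1<\dots<q_N$ and $v_1>\dots>v_N$ collapses by time $T$, for each $T>T_0$.
\end{theorem}

This contains Theorem~\ref{th:intro2}. Corollary~\ref{cor:alexander} follows from these two theorems and \cite{Al}.

\begin{theorem}\label{th:trapped}
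Let $N_*(r)$ be the least $N$ for which the line has a trapped vector. Then, as $r\to1$,
$$(1+o(1))\frac{\log(1/\eps)}\eps\leq N_*(r)\leq(2+o(1))\frac{\log(1/\eps)}\eps .$$
\end{theorem}

Definition~\ref{def:motion} also makes sense on the torus $(\Rr/L\Zz)^d$ with $L>2$. Fix an activity $z>0$ and a Maxwellian law on $\Rr^d$. The \textit{Gibbs state} $\Pp_L$ is the Poisson process of centres with intensity $z$, with independent Maxwellian velocities, conditioned on the absence of overlaps. The precise form of Corollary~\ref{cor:gas} is the following.

\begin{theorem}\label{th:gas}
Let $d\geq1$, $0<r<1$ and $T>0$. There is $c>0$ such that, for all large $L$,
$$\Pp_L(\text{the datum collapses by time }T)\geq1-e^{-cL^d}.$$
\end{theorem}

\section{Generic Initial Data}\label{sec:generic}

A contact is \textit{simple} if exactly one pair of balls touches and this pair is approaching. As long as all contacts are simple the dynamics is uniquely defined. We call a datum \textit{generic} if it never reaches a non-simple contact after finitely many simple ones. The following fact is standard, and we include its short proof.

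\begin{proposition}\label{prop:generic}
In $\Rr^d$ or on the torus, almost every datum is generic.
\end{proposition}

\begin{proof}
Let $\Omega_m$ be the open set of data whose first $m$ contacts exist and are simple. After the $m$-th collision, and until the next contact, $q(t)=\tilde q+t\tilde v$. The map $(q,v)\mapsto(\tilde q,\tilde v)$ is smooth on $\Omega_m$ by the implicit function theorem. Since $r>0$, each collision can be undone smoothly, so this map is a local diffeomorphism.

If the next contact is not simple, the curve $t\mapsto(\tilde q+t\tilde v,\tilde v)$ meets the set where two pairs touch, or where a touching pair has zero normal relative velocity. That set is a finite union of submanifolds of codimension two. Hence such $(\tilde q,\tilde v)$ form a null set, and so does its preimage in $\Omega_m$.
\end{proof}

A generic datum therefore collapses by time $T$ exactly when it has an infinite sequence of simple collisions at times $t_1<t_2<\dots<T$.

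\section{Trapping Cones}\label{sec:cones}

In this section $G$ is fixed and positions play no role.

\subsection{Rings}
For $f>0$ define the convex cone
$$K_f=\{Z>0\colon Z_k\geq e^{-f}Z_{k-1}\text{ and }Z_k\geq e^{-f}Z_{k+1}\text{ for all }k\}.$$
Two bonds of a ring are at most $N/2$ steps apart, so
\begin{equation}\label{eq:harnack}
\max_kZ_k\leq e^{fN/2}\min_kZ_k\qquad(Z\in K_f).
\end{equation}

\begin{proposition}\label{prop:ringcone}
Let $0<\omega\leq\eps$, and consider a ring with $c_k\geq1/\cosh\omega$ for all $k$.
\begin{enumerate}
\item If $GZ\geq0$ and $Z\neq0$, then $Z\in K_\omega$.
\item For every $f\in[\omega,\eps]$, the cone $K_f$ is trapping.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $c=1/\cosh\omega$.

(1) We have $Z>0$ because $G^{-1}$ has positive entries. Let $\mu$ be the largest of the ratios $Z_{k+1}/Z_k$. Their product is one, so $\mu\geq1$. At an index where the maximum is attained,
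$$2Z_k\geq c(Z_{k-1}+Z_{k+1})\geq c(\mu^{-1}+\mu)Z_k .$$
Thus $\mu\leq e^\omega$. The ratios $Z_{k-1}/Z_k$ are bounded in the same way.

(2) We have $\log(\alpha/r)=-\log(1-\eps/\alpha)\geq\eps/\alpha\geq\eps+\eps^2$ and $\log\cosh\omega\leq\omega^2/2\leq\eps^2$. Therefore $\alpha ce^{-f}\geq r$. Let $Z\in K_f$ and let $Z'=R_kZ$ be an admissible step. By \eqref{eq:Rk},
\begin{align*}
Z'_k&\geq\alpha cZ_{k-1}+(\alpha ce^{-f}-r)Z_k\\
&\geq\left(\alpha c+(\alpha ce^{-f}-r)e^{-f}\right)Z_{k-1}\\
&=e^{-f}(2\alpha c\cosh f-r)Z_{k-1}\ \geq\ e^{-f}Z_{k-1}.
\end{align*}
The last inequality uses $c\cosh f\geq1$. In particular $Z'_k>0$. Symmetrically, $Z'_k\geq e^{-f}Z_{k+1}$. The other inequalities defining $K_f$ persist because $Z'_k\leq Z_k$.
\end{proof}

\subsection{Lines}
On the line the constants have to depend on the distance to the ends.

\begin{defn}\label{def:profile}
Let $N\geq3$. A \textit{profile} is a sequence $\beta_0,\dots,\beta_{N-2}$ with $\beta_0=0$ such that, for each $1\leq j\leq N-2$, we have $0<\beta_j\leq j/(j+1)$ and one of the following holds:
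\begin{enumerate}
\item[(a)] $\alpha\beta_{j-1}\geq r$ and $\beta_j(2-\beta_{j-1})\leq1$;
\item[(b)] $\alpha\beta_{j-1}<r$ and $\beta_j\leq\alpha-(r-\alpha\beta_{j-1})/\beta_{N-1-j}$.
\end{enumerate}
\end{defn}

\begin{proposition}\label{prop:linecone}
Given a profile, the vectors $Z>0$ satisfying
\begin{align*}
Z_k&\geq\beta_kZ_{k+1}&&(1\leq k\leq N-2),\\
Z_k&\geq\beta_{N-k}Z_{k-1}&&(2\leq k\leq N-1)
\end{align*}
form a trapping cone. It contains every $Z\neq0$ with $GZ\geq0$.
\end{proposition}

\begin{proof}
If $GZ\geq0$ and $Z\neq0$, then $Z$ is positive, and it is concave on $\{0,\dots,N\}$ with zero end values. It satisfies the inequalities because $\beta_j\leq j/(j+1)$.

Let $Z$ belong to the cone and let $Z'=R_kZ$ be an admissible step. As before, only the lower bounds on $Z'_k$ need checking. By the symmetry $k\mapsto N-k$, it is enough to show that $Z'_k\geq\beta_jZ_{k-1}$ when $k\geq2$ and $j=N-k$. The inequality $Z_{k+1}\geq\beta_{j-1}Z_k$ also holds for $j=1$, and gives
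$$Z'_k\geq\alpha Z_{k-1}+(\alpha\beta_{j-1}-r)Z_k .$$
In case (a) we insert $Z_k\geq\beta_jZ_{k-1}$ and obtain
$$Z'_k/Z_{k-1}\geq\alpha(1+\beta_{j-1}\beta_j)-r\beta_j\geq(2\alpha-r)\beta_j=\beta_j .$$
In case (b) we insert $Z_k\leq Z_{k-1}/\beta_{k-1}$, where $k-1=N-1-j$, and reach the same conclusion.
\end{proof}

\begin{lemma}\label{lem:profile}
If \eqref{eq:Nline} holds, then a profile exists.
\end{lemma}

\begin{proof}
Put $\ell=\log(1/\eps)$ and $\gamma=\sqrt{2\ell}/(1+\sqrt{2\ell})$. Let $J\geq1$ be the least integer with $(1-\gamma\eps)^J\leq\eps/\alpha$. Then $J\leq1+\ell/(\gamma\eps)$. Since $2\ell/\gamma+1/(1-\gamma)=(1+\sqrt{2\ell})^2$, condition \eqref{eq:Nline} gives
\begin{equation}\label{eq:room}
N-2J\geq\frac1{(1-\gamma)\eps}.
\end{equation}
Define $\beta_j=1-x_j$, where
$$x_j=(1-\gamma\eps)^j\quad(0\leq j\leq J),\qquad\frac1{x_j}=\frac1{x_{j-1}}+1\quad(j>J).$$
The sequence $x_j$ is strictly decreasing. The condition $\alpha\beta_{j-1}\geq r$ is equivalent to $x_{j-1}\leq\eps/\alpha$, that is, to $j>J$. For such $j$ we have $\beta_j(2-\beta_{j-1})=1$, so (a) holds.

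Let $1\leq j\leq J$. By \eqref{eq:room}, $x_{N-1-j}\leq x_{N-1-J}\leq1/(N-2J)\leq(1-\gamma)\eps$. Hence
$$\beta_{N-1-j}\geq1-(1-\gamma)\eps\geq\frac\alpha{1-\gamma\eps}.$$
Since $r-\alpha\beta_{j-1}=\alpha x_{j-1}-\eps>0$, it follows that
$$\alpha-\frac{r-\alpha\beta_{j-1}}{\beta_{N-1-j}}\geq\alpha+\eps\,\frac{1-\gamma\eps}\alpha-(1-\gamma\eps)x_{j-1}\geq1-x_j .$$
So (b) holds. For these $j$ we also have $x_{j-1}>\eps/\alpha$, and therefore $x_j\geq\alpha x_{j-1}\geq x_{j-1}/(1+x_{j-1})$. Thus $1/x_j\leq1/x_{j-1}+1$ for all $j\geq1$, which gives $\beta_j\leq j/(j+1)$.
\end{proof}

\subsection{Escaping trajectories}
We now prove a converse for short lines.

\begin{proposition}\label{prop:escape}
If $\alpha^{N-1}>\eps$, then the line has no trapped vector.
\end{proposition}

\begin{proof}
In terms of velocities, an admissible step replaces a pair $v_k\geq v_{k+1}$ by
$$v_k'=\eps v_k+\alpha v_{k+1},\qquad v_{k+1}'=\alpha v_k+\eps v_{k+1}.$$
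We must \textit{sort} any given $v$, i.e.\ make it non-decreasing by finitely many such steps. We use induction on $N$, the case $N=1$ being trivial.

First sort $v_2,\dots,v_N$. If now $v_1\leq v_2$, we are done. Otherwise normalize $v_1=1$ and $v_2=0$ by an increasing affine map. Apply the steps $k=1,2,\dots$ in this order for as long as they are admissible. After the first step $v_1=\eps$, and after the $m$-th step $v_{m+1}\geq\alpha^m$. The process either reaches the last rod or stops behind a faster one. In both cases we end with $v_N\geq\alpha^{N-1}>v_1$. No step increases $v_1$ or decreases $v_N$.

Now run through the bonds cyclically, applying each step which is admissible. Here we use the zigzag argument of \cite[Section~4]{DGS}. A step moves two velocities by $\alpha g_k$ each, and raises the bounded quantity $\sum_iiv_i$ by $\alpha g_k$. So the path of velocities has finite length and converges. Its limit is non-decreasing, because every bond is examined infinitely often. The limit also satisfies $v_1<v_N$. Hence, after finitely many steps, there is $k$ with $\max_{i\leq k}v_i<\min_{i>k}v_i$.

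Sort these two groups separately. Each step takes convex combinations, so the groups remain separated, and $v$ is sorted.
\end{proof}

\section{Uniform Contraction}\label{sec:contraction}

In this section $d\geq2$ and $N(1-r)\geq10^4$. Thus $N\geq10^4$ and $\eps\geq5000/N$. We fix
$$\omega=\frac7N,\qquad\delta=\frac1{300},\qquad\eta=\frac\delta{20}.$$

\subsection{Motions near the polygon}
At the regular polygon $\bar q$ we have $c_k=\cos(2\pi/N)$, and
$$\cos\frac{2\pi}N\cosh\frac7N\geq\left(1-\frac{20}{N^2}\right)\left(1+\frac{24}{N^2}\right)>1 .$$
Choose $\rho_0>0$ so that, on the set $\mathcal Q=\{q\colon\max_i|q_i-\bar q_i|\leq\rho_0\}$, non-consecutive balls do not touch and $1/\cosh\omega\leq c_k<1$. Proposition~\ref{prop:ringcone} then applies to $G(q)$ for every $q\in\mathcal Q$.

Consider a motion on $[0,T]$ which stays in $\mathcal Q$ and has $\sum_i|v_i|^2\leq1$. Between collisions $\dot X+P=-G^{-1}\dot GX$. The quantities $G$, $X$ and $P$ are smooth functions of $(q,v)$. By compactness there is $C\geq1$, independent of the motion, such that between collisions
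\begin{equation}\label{eq:flight}
\norm P,\ \|\dot P\|,\ \|\dot X\|\leq C,\qquad\|\dot X+P\|\leq C\norm X .
\end{equation}

Whenever $P(t)>0$, define
$$H(t)=\min_kP_k(t),\qquad\tau(t)=\max_k\frac{X_k(t)}{P_k(t)},\qquad\zeta(t)=\frac{\tau(t)}{H(t)}.$$
The definition of $\tau$ is suggested by the convex hull description of sticky particles on the line \cite{BG}, where it is the time left until all particles have merged. The ratio $\zeta$ is a many-body analogue of the Zhou--Kadanoff parameter of \cite{DV2}.

\begin{lemma}\label{lem:nonzero}
If $t<T$ and $P(t)>0$, then $X(t)\in K_\omega$. In particular $\tau(t)>0$.
\end{lemma}

\begin{proof}
If $X(t)=0$, then all gaps vanish. The balls do not overlap just after time $t$, so $g(t)\leq0$ and $P(t)\leq0$, a contradiction. Hence $X(t)\neq0$, and Proposition~\ref{prop:ringcone}(1) applies.
\end{proof}

\subsection{Contraction of the time scale}
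The next lemma passes from the narrow cone to the wide one. It is the place where $N(1-r)$ has to be large.

\begin{lemma}\label{lem:wide}
If $P,X\in K_{8/N}$ and $X\leq\tau P$, then $Z=(1+\delta)\tau P-X$ belongs to $K_\eps$.
\end{lemma}

\begin{proof}
We have $Z\geq\delta\tau P>0$, and
$$|Z_{k\pm1}-Z_k|\leq(e^{8/N}-1)(2+\delta)\tau P_k\leq601\,(e^{8/N}-1)Z_k .$$
Since $e^{8/N}-1\leq8.01/N$, the right side is at most $(5000/N)Z_k\leq\eps Z_k$. Hence $Z_{k\pm1}\leq e^\eps Z_k$ for every $k$.
\end{proof}

Put $C_1=480\,C$ and $\zeta_*=\eta/(960\,C^2N)$.

\begin{proposition}\label{prop:contraction}
Suppose that $P(t_0)\in K_f$ at some time $t_0$, where
$$f\geq\omega,\qquad\zeta(t_0)\leq\zeta_*,\qquad f+C_1\zeta(t_0)\leq\frac8N,\qquad t_0+\tau(t_0)<T .$$
Then at time $t_1=t_0+(1-\delta)\tau(t_0)$,
$$P(t_1)\in K_{f+C_1\zeta(t_0)},\qquad H(t_1)\geq\frac{H(t_0)}{120},\qquad\tau(t_1)\leq\frac{\tau(t_0)}{144}.$$
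\end{proposition}

\begin{proof}
Shift time so that $t_0=0$, and write $\tau_0=\tau(0)$ and $H_0=H(0)$. For $0\leq t\leq t_1$ set
$$f(t)=f+\frac{C_1t}{H_0},\qquad\sigma(t)=(1+\delta)\tau_0-(1-\eta)t,\qquad Z=\sigma P-X .$$
Then $\omega\leq f(t)\leq8/N$ and $0<\sigma(t)\leq(1+\delta+\eta)\tau_0-t$. By \eqref{eq:flight} we have $\norm{X(t)}\leq2C\tau_0$, so that
\begin{equation}\label{eq:error}
\|\dot X+P\|\leq2C^2\tau_0 .
\end{equation}
We will prove that, throughout $[0,t_1]$,
\begin{equation}\label{eq:both}
P(t)\in K_{f(t)}\qquad\text{and}\qquad Z(t)\in K_\eps .
\end{equation}

\smallskip\noindent\textit{Step 1: whenever \eqref{eq:both} holds, $H(t)\geq H_0/120$.}
Choose $k$ with $X_k(0)=\tau_0P_k(0)$. Collisions do not increase $P_k$, so $P_k(t)\leq P_k(0)+C\tau_0$ on the whole interval. With \eqref{eq:error} this gives
$$X_k(t)\geq(\tau_0-t)P_k(0)-3C^2\tau_0^2\geq\big((1-\eta)\tau_0-t\big)P_k(0).$$
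Here we used $3C^2\tau_0\leq3C^2\zeta_*H_0\leq\eta P_k(0)$. Since $Z_k(t)>0$ and $t\leq(1-\delta)\tau_0$,
$$P_k(t)\geq\frac{X_k(t)}{\sigma(t)}\geq\frac{(1-\eta)\tau_0-t}{(1+\delta+\eta)\tau_0-t}\,H_0\geq\frac{\delta-\eta}{2\delta+\eta}\,H_0=\frac{19}{41}H_0 .$$
By \eqref{eq:harnack}, $H(t)\geq e^{-4}P_k(t)$. The claim follows from $41e^4/19<120$.

\smallskip\noindent\textit{Step 2: \eqref{eq:both} holds at $t=0$ and is preserved by collisions.}
The first assertion follows from Lemmas~\ref{lem:nonzero} and~\ref{lem:wide}. The second follows from Lemma~\ref{lem:collision} and Proposition~\ref{prop:ringcone}(2).

\smallskip\noindent\textit{Step 3: \eqref{eq:both} is preserved by free flight.}
Suppose that \eqref{eq:both} holds at the beginning of a flight. Consider the longest initial part of this flight on which $H(t)\geq H_0/240$. On this part,
$$\left|\frac d{dt}\log\frac{P_{k+1}}{P_k}\right|\leq\frac{480\,C}{H_0}=\dot f ,$$
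so $P(t)$ stays in $K_{f(t)}$. Moreover $\dot Z=\eta P+E$, where $E=\sigma\dot P-(\dot X+P)$. By \eqref{eq:flight} and \eqref{eq:error},
$$\norm E\leq4C^2\tau_0\leq960\,C^2\zeta_*H(t)=\frac{\eta H(t)}N .$$
Thus $\dot Z>0$, and the ratio of two neighbouring entries of $\dot Z$ is at most $e^{8/N}(N+1)/(N-1)\leq e^\eps$. So $\dot Z\in K_\eps$. This cone is defined by linear inequalities, and hence $Z$ stays in it.

Step~1 now gives $H(t)\geq H_0/120$ on the part of the flight under consideration. By continuity, that part is the whole flight.

\smallskip
A motion has finitely many collisions, so Steps~2 and~3 prove \eqref{eq:both}. The first two conclusions follow. Finally, $Z(t_1)>0$ gives
$$\tau(t_1)\leq\sigma(t_1)\leq(2\delta+\eta)\tau_0=\frac{41}{6000}\,\tau_0\leq\frac{\tau_0}{144},$$
which is the third.
\end{proof}

\section{Proofs of the Main Statements}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:ring}]
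Choose $\rho>0$ with $5\rho\leq\rho_0$, $2\rho\leq\zeta_*$ and $12C_1\rho\leq1/N$. Suppose that a datum as in the statement has a motion on $[0,T]$, where $T=2T_0$. All speeds stay below one and $T\leq4\rho$, so the motion stays in $\mathcal Q$.

At time zero, $P\in K_\omega$ by Proposition~\ref{prop:ringcone}(1). From $s\leq T_0g$ we get $X\leq T_0P$, and from $P>0$ we get $2P_k\geq g_k$. Hence $\tau(0)\leq T_0$ and $\zeta(0)\leq2\rho$.

Put $t_0=0$ and $t_{j+1}=t_j+(1-\delta)\tau(t_j)$. By induction, Proposition~\ref{prop:contraction} gives
$$\tau(t_j)\leq144^{-j}T_0,\qquad\zeta(t_j)\leq2\rho\,(5/6)^j,\qquad P(t_j)\in K_{f_j},$$
where $f_j=\omega+C_1\sum_{i<j}\zeta(t_i)$. Its hypotheses hold at every stage, since $f_{j+1}\leq\omega+12C_1\rho\leq8/N$ and $t_j+\tau(t_j)\leq\frac{144}{143}T_0$.

The times $t_j$ increase strictly to a limit $t_*<T$, and $t_*-t_j\leq2\tau(t_j)$. As $\norm{X(t_j)}\leq C\tau(t_j)$, we have $X(t_*)=0$. For large $j$ there is no collision in $(t_j,t_*)$, so just before $t_*$ all entries of $P$ are at least
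$$H(t_j)-2C\tau(t_j)=H(t_j)\big(1-2C\zeta(t_j)\big)>0 .$$
Hence the left limit of $P$ at $t_*$ belongs to $K_{8/N}$. This cone is trapping, so $P$ is still positive after the finitely many collisions at $t_*$. Since $X(t_*)=0$, this contradicts Lemma~\ref{lem:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:line}]
Suppose that there is a motion on $[0,T]$, and put
$$Z(t)=(T-t)P(t)-X(t).$$
On the line, $\dot P=0$ and $\dot X=-P$ between collisions. Thus $Z$ changes only at collisions, where it undergoes admissible steps by Lemma~\ref{lem:collision}. Since $T>T_0$, we have $GZ(0)=Tg(0)-s(0)>0$. By Lemma~\ref{lem:profile} and Proposition~\ref{prop:linecone}, $Z(0)$ lies in a trapping cone. Hence $Z(T)>0$. But $Z(T)=-X(T)\leq0$.
\end{proof}

\begin{remark}\label{rem:smaller}
A collision with a restitution coefficient in $[0,r]$ sends $Z$ to a convex combination of $Z$ and $R_kZ$. It therefore preserves the trapping cones for $r$. Both proofs remain valid if the coefficient varies arbitrarily in $[0,r]$ from one collision to the next.
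\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:trapped}]
The upper bound follows from Lemma~\ref{lem:profile} and Proposition~\ref{prop:linecone}. Proposition~\ref{prop:escape} gives $N_*(r)-1\geq\log(1/\eps)/\log(1/\alpha)$, and $\log(1/\alpha)=(1+o(1))\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gas}]
Fix a number $N$ of balls to which Theorem~\ref{th:ring} or Theorem~\ref{th:line} applies. Taking the gaps small, we find $R>0$ with the following property. For every $t\in(0,1]$ there is a non-empty open set $U_t$ of data of $N$ balls which collapse by time $t$ and satisfy $|q_i|<R-1$ and $\sum_i|v_i|^2<1$. Call a translate of such a datum a \textit{cluster}. As long as no other ball touches it, a cluster stays within distance $R$ of its centre during $[0,t]$.

For large $L$, choose $n\geq c_0L^d$ disjoint open balls of radius $R+3$ in the torus, and call them \textit{cells}. The hard-core process $\Pp_L$ is stochastically dominated by the Poisson process of intensity $z$ \cite{GK}. Let $p_0>0$ be the probability that this Poisson process has no point in a given cell. By Chernoff's bound there are $C_0,c_1>0$ such that, with $\Pp_L$-probability at least $1-e^{-c_1L^d}$,
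\begin{equation}\label{eq:typical}
\text{at least $p_0n/2$ cells contain no centre,}\qquad\sum_i(1+|v_i|^2)\leq C_0n .
\end{equation}
Put $t=\min\{T,1,p_0/(4C_0)\}$. Let $\mathcal A$ be the set of generic data which satisfy \eqref{eq:typical} and have a motion on $[0,t]$. This motion is unique. By Proposition~\ref{prop:generic}, it suffices to show that $\Pp_L(\mathcal A)$ is exponentially small.

Given $\xi\in\mathcal A$, call a cell \textit{free} if it is initially empty and no centre of a ball comes within distance $R+2$ of its centre during $[0,t]$. In an empty cell which is not free, some ball travels a distance of at least one. The energy does not increase, so the total distance travelled by all balls is at most $tC_0n\leq p_0n/4$. Hence at least $p_0n/4$ cells are free.

For a set $S$ of cells, let $\mathcal A_S$ consist of the data obtained as follows. Take $\xi\in\mathcal A$ for which all cells of $S$ are free, and add a cluster at the centre of each of them. This creates no overlap. By the independence properties of the Poisson process,
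$$\Pp_L(\mathcal A_S)=p^{|S|}\,\Pp_L\big(\xi\in\mathcal A\colon\text{all cells of $S$ are free}\big).$$
Here $p>0$ is the Poisson probability that the content of a cell is a cluster centred in it, divided by $p_0$. It does not depend on $L$.

We claim that the sets $\mathcal A_S$ are disjoint. Suppose that one datum is obtained both from $(\xi_1,S_1)$ and from $(\xi_2,S_2)$, with $S_1\neq S_2$. Let $\xi_0$ be its part outside the cells of $S_1\cup S_2$. Then $\xi_1$ consists of $\xi_0$ and clusters in the cells of $S_2\setminus S_1$, and symmetrically for $\xi_2$.

Suppose there is a first time at which, in either of the two motions, a ball of $\xi_0$ comes within distance $R+2$ of the centre of a cell of $S_1\cup S_2$. Up to that time $\xi_0$ has touched no cluster, so it has moved identically in both motions. The cell in question is therefore free for neither $\xi_1$ nor $\xi_2$, which is impossible. Thus the clusters of $\xi_1$ and $\xi_2$ are never touched during $[0,t]$. There is at least one such cluster, and it then has a motion on $[0,t]$. This contradicts the definition of $U_t$ and proves the claim.

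Summing over $S$ we obtain
$$1\geq\sum_S\Pp_L(\mathcal A_S)\geq(1+p)^{p_0n/4}\,\Pp_L(\mathcal A),$$
as required.
\end{proof}

\section{Examples}\label{sec:examples}

The proof of Theorem~\ref{th:line} uses \eqref{eq:Nline} only to produce a profile. By Remark~\ref{rem:smaller}, a profile for one value of $r$ gives the conclusion of that theorem for all smaller values as well.

\subsection{Few rods}

\begin{proposition}
Every datum of $N$ rods with strictly decreasing velocities collapses in each of the following cases:
\begin{enumerate}
\item $N=3$ and $r\leq7-4\sqrt3$;
\item $N=4$ and $r\leq3-2\sqrt2$;
\item $N=5$ and $r\leq1/5$.
\end{enumerate}
\end{proposition}

\begin{proof}
We give a profile for the largest value of $r$ in each case.

(1) Here $\alpha^2=4r$, and $\beta_1=\alpha/2$ satisfies (b) with equality.

(2) Here $\alpha=2-\sqrt2$ and $\alpha^2=2r$. Take $\beta_1=\alpha/2$ and $\beta_2=\alpha$. Then (b) holds for $j=1$ and (a) holds for $j=2$.

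(3) Here $\alpha=0.6$. Take $(\beta_1,\beta_2,\beta_3)=(0.31,0.57,0.69)$. Condition (b) holds for $j=1,2$, since $0.31\leq0.6-0.2/0.69$ and $0.57\leq0.6-0.014/0.57$. Condition (a) holds for $j=3$, since $0.69\cdot1.43\leq1$.
\end{proof}

Case (1) recovers the known sharp range for three rods \cite{MY92,CGM}. Case (2) covers a whole interval of $r$, including the values between the stability windows of \cite{CDKK}.

\subsection{Weak inelasticity}
For $r=0.9$, Theorem~\ref{th:line} applies to every $N\geq240$, while Proposition~\ref{prop:escape} shows that a line with $N\leq59$ has no trapped vector. For $r=0.99$, Theorem~\ref{th:line} applies to every $N\geq3624$.

With our constants, rings need many more balls at these values of $r$. As $r\to1$, however, the ring of Theorem~\ref{th:ring} uses only $O(1/\eps)$ balls. By Theorem~\ref{th:trapped}, a line of that length has no trapped vector when $\eps$ is small.

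\end{document}
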